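\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\Ol}{\mathcal O}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\pu}{\mathbb P^1}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\DeclareMathOperator{\loc}{Locus}
\DeclareMathOperator{\pic}{Pic}
\DeclareMathOperator{\cone}{NE}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\bs}{Bs}
\DeclareMathOperator{\rk}{rk}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Fano manifolds of large index close to the Mukai bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Fano manifold of index $r$, Picard number $\rho$ and dimension at most $\rho(r-1)+\delta$ has a complete intersection Cox ring, provided that $r$ is large with respect to $\rho$ and $\delta$. The number and the degrees of the equations are bounded independently of $r$.
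\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a {\sf Fano manifold}, that is, a complex projective manifold with $-K_X$ ample. Denote by $n$ its dimension, by $\rho$ its Picard number and by $r$ its {\sf index}, the divisibility of $-K_X$ in $\pic(X)$. Mukai conjectured that the {\sf defect}
$$\delta=n-\rho(r-1)$$
is never negative, and that it vanishes only for $(\mathbb P^{r-1})^\rho$. This was recently proved in \cite{OA}, even with the index replaced by the {\sf pseudoindex}, the least anticanonical degree of a rational curve.

The classification of Fano manifolds of large index has advanced by one value of $\delta$ at a time. For $\rho=1$, the values $\delta\le 3$ are the work of Kobayashi and Ochiai, Fujita and Mukai \cite{KO,FuT,Mu}. For $\delta=4$ fundamental divisors are known to exist \cite{Liu}, but there is no classification. For $\rho=2$, the values $\delta\le 2$ lead to the manifolds of middle index studied by Wi\'sniewski and others \cite{Wi}. The case $\delta=1$ is treated for all $\rho$ in \cite{Li}. The ruled fivefolds of index two in the two main theorems of Novelli and Occhetta \cite{NO} have $(\rho,\delta)=(3,2)$ and $(2,3)$. As explained in \cite{NO}, two obstacles block the way to larger defect: one does not know that the fundamental system has good members, and a ladder of such members would end on varieties which are not classified.

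Here we describe all Fano manifolds with given $\rho$ and $\delta$, apart from those of bounded dimension. We work under the following slightly weaker assumption.

\medskip
\noindent $(*)$ \quad {\it $X$ is a Fano manifold of Picard number $\rho$ and dimension $n\le\rho(r-1)+\delta$, where $r\ge2$ and $\delta\ge 0$ are integers, and $L$ is an ample line bundle such that $-K_X-rL$ is nef.}
\medskip

A {\sf line} will be a rational curve of degree one with respect to $L$.

Section \ref{back} gathers the tools we need. In section \ref{chains} we construct chains of rational curves whose classes span $N_1(X)$. In section \ref{scone} we use them to determine the cone of curves together with its integral structure.

\begin{theorem}\label{tcone}
Assume $(*)$ and $r\ge 2\rho\delta+2$. Then $\cone(X)$ is spanned by the classes of $\rho$ lines, and these classes are dual to a basis $H_1,\dots,H_\rho$ of $\pic(X)$. In particular the $H_j$ are nef, $L=\sum H_j$, and $-K_X=\sum d_jH_j$ with $d_j\ge r$.
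\end{theorem}

We can then identify $\pic(X)$ with $\Z^\rho$ and consider the {\sf Cox ring}
$$R=\bigoplus_{a\in\Z^\rho}H^0(X,a_1H_1+\dots+a_\rho H_\rho).$$
We write $|a|=\sum|a_j|$. In section \ref{shilb} we bound the Hilbert series of $R$. In section \ref{sladder} this bound produces sections of the $H_j$, and a ladder which ends in a bounded family. The last section completes the proof of the main result.

\begin{theorem}\label{main}
For every $\rho$ and $\delta$ there are constants $r_0$ and $C$ such that, if $X$ satisfies $(*)$ with $r\ge r_0$, then its Cox ring is a complete intersection:
$$R\simeq \C[x_{j,i},\,y_1,\dots,y_p]/(F_1,\dots,F_q),\qquad 1\le j\le\rho,\quad 1\le i\le s_j.$$
Here $F_1,\dots,F_q$ is a homogeneous regular sequence, and
\begin{enumerate}
\item $\deg x_{j,i}=H_j$ and $s_j\ge d_j-C$;
\item the numbers $p$, $q$, $|\deg y_k|$ and $|\deg F_l|$ are at most $C$.
\end{enumerate}
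\end{theorem}

Thus $X$ is a complete intersection in a toric variety. For given $\rho$ and $\delta$ only finitely many patterns of weights and degrees occur, up to adding variables of degree $H_j$. The following consequences are immediate.

\begin{corollary}
Fix $k$, and let $X$ be a Fano manifold of index $r$ whose dimension $n$ is large with respect to $k$.
\begin{enumerate}
\item If $r\ge n-k$, then $X$ is a weighted complete intersection.
\item If $r\ge n/2-k$ and $\rho\ge2$, then $\rho=2$ and the Cox ring of $X$ is a complete intersection.
\end{enumerate}
In both cases, and more generally under the assumptions of theorem \ref{main}, every nef line bundle on $X$ has a nonzero section.
\end{corollary}

A lower bound on $r$ is necessary. The Grassmannian of lines in $\mathbb P^{r-1}$ has $\rho=1$ and $\delta=r-3$, and for $r\ge5$ its Cox ring is not a complete intersection. We do not compute $r_0$. We also do not treat the pseudoindex in place of the index; this is tied to the existence of lines on Fano manifolds of Picard number one, a problem mentioned in \cite{NO} which we do not solve.

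Some comments on related work are in order. For $\rho\ge2$ the integrality in theorem \ref{tcone} relies on a recent theorem of Hu and Wu \cite{HW}, recalled below. Proposition \ref{chain}, applied to a point, gives back the inequality of \cite{OA}. We prove it because we need the chains themselves; the argument is a repeated bend and break, in the spirit of \cite{JLR}. Decompositions of $-K_X$ into nef divisors were used in \cite{EFG} to characterize products of projective spaces. The use of slopes of jet bundles on Fano manifolds goes back to \cite{RC}, and the study of ladders through log canonical centers follows \cite{Am}. The dimension count at the very end is borrowed from the proofs of Babylonian tower theorems, see \cite{Co}.

\section{Background material}\label{back}

\subsection{Families of rational curves}
We follow \cite{Ko}. For a closed subset $S\subset X$ we denote by $N_1(S)\subset N_1(X)$ the span of the classes of the curves in $S$. Let $W$ be an unsplit family of rational curves of anticanonical degree $d$, and let $z\in\loc(W)$. We use the following facts, for which we refer to \cite[II.1, II.4.19, IV.2.6]{Ko} and \cite[Section 5]{ACO}.
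\begin{itemize}
\item[(a)] $\dim W\ge n+d-3$, and only finitely many curves of $W$ pass through two distinct points.
\item[(b)] $\dim\loc(W_z)\ge d-1+\codim\loc(W)$.
\item[(c)] Let $S$ be closed. Every curve in the union of the members of $W$ which meet $S$ has class $\Gamma+b[W]$, where $\Gamma$ is an effective rational cycle on $S$ and $b\in\mathbb Q$. In particular $N_1(\loc(W_z))$ is spanned by $[W]$.
\end{itemize}

Let $y$ be a point of a Fano manifold $X$. The classes of very free rational curves through $y$ are Zariski dense in $N_1(X)$. Indeed, there is such a curve, and by gluing and smoothing we can add to its class the class of any very free curve. The latter classes span $N_1(X)$, since every rational curve can be smoothed to a very free one after attaching very free teeth \cite[II.7, IV.3.9]{Ko}.

\begin{theorem}\cite[Theorem 1.1]{HW}\label{hw}
If $X$ is a rationally connected complex projective manifold, then $H_2(X,\Z)$ is generated by classes of rational curves.
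\end{theorem}

\subsection{Stable maps with two marked points}
Let $B\ne0$ be a numerical class, and let $(\Gamma,p,q,f)$ be a point of $\overline M_{0,2}(X,B)$. The nodes which separate $p$ from $q$ divide $\Gamma$ into a chain of connected curves $\Gamma_0\ni p,\ \Gamma_1,\dots,\Gamma_m\ni q$, which we call {\sf blocks}. By stability every block has nonzero class.

Let $\psi$ be the cotangent line at $p$. For each class $\gamma$ there is a boundary line bundle $\Delta_\gamma$. It has a section which vanishes exactly on the maps having a separating node whose $q$-side has class $\gamma$. For every divisor $D$ on $X$ we have the numerical equivalence
\begin{equation}\label{lp}
ev_q^*D-ev_p^*D\equiv (D\cdot B)\,\psi-\sum_\gamma (D\cdot\gamma)\,\Delta_\gamma.
\end{equation}
For very ample $D$ this is the pullback of the relation \cite[Theorem 1]{LP} for projective space, and the general case follows by linearity.

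Fix $x\in X$, and embed $X$ in $\mathbb P^N$ so that $x=(1:0:\dots:0)$. Let $d$ be the degree of $B$. Given a stable map with $f(p)=x$, let $\Gamma_p$ be the irreducible component containing $p$. Choose a coordinate $t$ on $\Gamma_p$ with $t(p)=\infty$, which vanishes at $q$ or at the node leading to $q$. Take polynomials defining $f_{|\Gamma_p}$ and multiply them by $\prod(t-t_k)^{e_k}$, where the $t_k$ are the nodes on $\Gamma_p$ and the $e_k$ are the degrees of the branches attached there. We obtain polynomials $P_0,\dots,P_N$, with $P_0$ monic of degree $d$ and the others of lower degree.

These polynomials vary algebraically, being the image of the graph under Givental's morphism \cite{Gi}. The coefficients of $t^{d-k}$, for $k\ge1$, are sections of $\psi^{\otimes k}$, and by stability they have no common zero. They define a morphism
$$u:ev_p^{-1}(x)\longrightarrow \mathbb P$$
to a weighted projective space, with $u^*\Ol(1)=\psi$ as $\mathbb Q$-divisors. The morphism $u$ is injective on the set of maps with irreducible source.

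\subsection{Slopes and foliations}
Let $Y$ be a $\mathbb Q$-factorial projective variety, and let $\alpha$ be a curve class which is nonnegative on effective divisors. Torsion free sheaves have Harder--Narasimhan filtrations with respect to $\alpha$, and these are compatible with reflexive tensor operations \cite{GKP}. The {\sf slopes} of a sheaf are those of its Harder--Narasimhan factors, each repeated as many times as the rank of the factor. We need the following results.
\begin{itemize}
\item[(d)] A step of the Harder--Narasimhan filtration of $T_Y$ whose slopes are all positive is a foliation with algebraic leaves (\cite[Theorem 1.1]{CP}, applied on a resolution).
\item[(e)] Let $\F$ be a foliation with algebraic leaves, $\widetilde Z$ a resolution of the closure of a general leaf, and $N$ a nef divisor. If $K_{\widetilde Z}+N$ is pseudoeffective, then so is $K_\F+N$ (\cite[Section 2]{Ho}; see also \cite{CP}).
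\item[(f)] If $X$ is a Fano manifold, then the determinant of every nonzero torsion free quotient of $T_X$ is pseudoeffective \cite{Ou}. It is also nontrivial, because $X$ has no holomorphic forms of positive degree.
\end{itemize}

\section{Chains of rational curves}\label{chains}

\begin{proposition}\label{chain}
Let $X$ be a Fano manifold of pseudoindex at least two, and let $S\subsetneq X$ be an irreducible closed subset. Then there is a chain $\Gamma_1,\dots,\Gamma_m$, $m\ge 0$, of connected curves with rational components, with $\Gamma_m$ meeting $S$, whose classes $\gamma_i\neq 0$ span $N_1(X)/N_1(S)$ and satisfy
\begin{equation}\label{sum}
\sum_{i=1}^m(-K_X\cdot\gamma_i-1)\le\codim S.
\end{equation}
\end{proposition}

{\bf Proof.}\quad Set $c=\codim S$. There are finitely many effective classes of anticanonical degree at most $n+1$. Choose the class $B$ of a very free curve through a point of $S$, such that $-K_X\cdot B>2n+1$ and $B$ lies in no proper subspace spanned by $N_1(S)$ and some of those classes. Let $x\in X$ be general, so that all rational curves through $x$ of degree at most $-K_X\cdot B$ are free.

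Let $M\subset\overline M_{0,2}(X,B)$ be the closed set where $f(p)=x$ and $f(q)\in S$. Consider an irreducible closed subset $P\subset M$ whose general member has $m$ separating nodes. We call $P$ {\sf admissible} if $u_{|P}$ is generically finite and
$$\dim P\ge -K_X\cdot B-c-1-m.$$
The very free curves from $x$ to $S$ give an admissible subset with $m=0$.

Let $P$ be admissible, and let $\gamma_0,\dots,\gamma_m$ be the classes of the blocks of its general member. Suppose that the component $\Gamma_p$ has class $\beta$ and carries $s$ branches which do not contain $q$. The value of $u$ is determined by $f_{|\Gamma_p}$ and by the $s$ attaching points, up to rescaling $t$. Since $f_{|\Gamma_p}$ is free or constant,
$$\dim P=\dim u(P)\le -K_X\cdot\beta+s-1\le -K_X\cdot\gamma_0-1.$$
The two bounds on $\dim P$ give \eqref{sum}. In particular $m\le n$, $\dim P>0$, and $-K_X\cdot\gamma_i\le n+1$ for $i\ge1$.

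Now choose $P$ with $m$ maximal, and suppose that $N_1(S),\gamma_1,\dots,\gamma_m$ span a proper subspace. This subspace does not contain $B$, so there is a $\mathbb Q$-divisor $D$ which vanishes on it and has $D\cdot B=1$. On $P$, formula \eqref{lp} reads
$$\psi\equiv\sum_\gamma(D\cdot\gamma)\,\Delta_\gamma.$$
Since $\psi^{\dim P}\cdot P>0$, there is a class $\gamma$ with $D\cdot\gamma\ne0$ and $\psi^{\dim P-1}\cdot\Delta_\gamma\cdot P\ne0$.

This class is not of the form $\gamma_i+\dots+\gamma_m$ with $i\ge1$, so the section of $\Delta_\gamma$ does not vanish identically on $P$. Some component $P'$ of its zero divisor satisfies $\psi^{\dim P'}\cdot P'\ne0$, which means that $u_{|P'}$ is generically finite. The members of $P'$ have at least $m+1$ separating nodes. Hence $P'$ is admissible, contradicting the maximality of $m$.\qed

\medskip
For the rest of this section we assume $(*)$ and $r\ge\delta+2$.

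\begin{corollary}\label{lines}
The following hold.
\begin{enumerate}
\item Every rational curve on $X$ is numerically a sum of lines.
\item For a family of lines $W$ we have $\dim\loc(W_z)\le r-1+\delta$ for all $z$, and $\codim\loc(W)\le\delta$.
\item There are families of lines $V_1,\dots,V_\rho$, with independent classes, such that for every $y\in X$ there is a chain $\ell_1,\dots,\ell_\rho$ with $\ell_j\in V_j$ and $y\in\ell_\rho$.
\end{enumerate}
\end{corollary}

{\bf Proof.}\quad Let $W$ be any unsplit family, and let $S$ be a component of $\loc(W_z)$. By (c) and proposition \ref{chain}, $\codim S\ge(\rho-1)(r-1)$, so $\dim S\le r-1+\delta$. By (b) we get $\codim\loc(W)\le\delta$ and $-K_X\cdot W\le r+\delta<2r$, so $W$ is a family of lines. This proves (2). It also proves (1), since every rational curve is numerically a sum of members of unsplit families.

Next apply the proposition to $S=\{y\}$. We have $m\ge\rho$, and each summand in \eqref{sum} is at least $r(L\cdot\gamma_i)-1$. As $\delta\le r-2$, this forces $m=\rho$ and $L\cdot\gamma_i=1$ for all $i$. There are finitely many sequences of $\rho$ families of lines, and each of them works for a closed set of points $y$. So one of them works for all $y$.\qed

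\begin{lemma}\label{meet}
Let $Y,Y'\subset X$ be irreducible closed subsets of codimensions $c,c'$, joined by a chain of $m\ge1$ lines. If $c+c'+(m-1)\delta<r$, then $Y\cap Y'\ne\emptyset$.
\end{lemma}

{\bf Proof.}\quad Let $m=1$, and suppose that $Y\cap Y'=\emptyset$. By (a) there is a complete irreducible family $T$ of lines with two marked points, one mapping to $Y$ and one to $Y'$, with
$$\dim T\ge n+r-1-c-c'\ge n.$$
All nonempty fibers of the map from the universal line over $T$ to $X$ then have positive dimension. The image is not contained in $Y\cup Y'$, because lines are connected. Take a complete curve in the fiber over a point $v\notin Y\cup Y'$, and pull back the universal line to its normalization.

We obtain a ruled surface with three disjoint sections, mapping to $Y$, $Y'$ and $v$. This surface is a product, and one of its horizontal sections is contracted in $X$. Hence all of them are contracted. So the marked line does not move, a contradiction.

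Let $m>1$, and let $\ell\in W$ be the line of the chain which meets $Y$. The lines of $W$ with a marked point in $Y$ have a component $T$ containing $\ell$, with $\dim T\ge n+r-2-c$. By corollary \ref{lines} (2), the fibers of the evaluation at the marked point have dimension at most $r-2+\delta$. So the lines of $T$ sweep out an irreducible closed set $Y_1\supset\ell$ of codimension at most $c+\delta$. By induction $Y_1$ meets $Y'$. Thus a single line joins $Y$ and $Y'$, and the first case applies.\qed

\begin{lemma}\label{sweep}
Let $W_1,\dots,W_\rho$ be families of lines with independent classes, whose loci contain a point $z$. Then $z$ lies on an irreducible closed set $G$ of codimension at most $\delta$, such that the class of every curve in $G$ has nonnegative first coordinate in the basis $[W_1],\dots,[W_\rho]$.
\end{lemma}

{\bf Proof.}\quad This is the construction of \cite[Section 5]{ACO}. Put $G_0=\{z\}$. Among the lines of $W_i$ with a marked point in $G_{i-1}$, choose a component $T_i$ containing a line marked at $z$. Let $G_i\ni z$ be the union of the lines of $T_i$. By (a), $\dim T_i\ge\dim G_{i-1}+r-2$. By (c) and induction, the curves in $G_i$ are combinations of $[W_1],\dots,[W_i]$ with nonnegative first coefficient.

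Since $[W_i]\notin N_1(G_{i-1})$, we have $G_i\not\subset G_{i-1}$, and $\loc((W_i)_v)\cap G_{i-1}$ is finite for every $v$. So a point $v\notin G_{i-1}$ lies on only finitely many members of $T_i$. Therefore $\dim G_i\ge\dim G_{i-1}+r-1$, and we take $G=G_\rho$.\qed

\section{Proof of theorem \ref{tcone}}\label{scone}

Let $V_1,\dots,V_\rho$ be as in corollary \ref{lines}, and let $W$ be any family of lines. We first show that the loci of $W,V_1,\dots,V_\rho$ have a common point.

Note that $\loc(V_\rho)=X$. Let $j<\rho$, and let $Y$ be irreducible of codimension at most $(\rho-1)\delta$. By corollary \ref{lines} (3), $Y$ is joined to $\loc(V_j)$ by at most $\rho-1$ lines. Since $(2\rho-2)\delta<r$, lemma \ref{meet} shows that $Y$ meets $\loc(V_j)$. The components of the intersection have codimension at most $\codim Y+\delta$. Starting from $Y=\loc(W)$ and taking $j=1,\dots,\rho-1$ in turn, we find a common point $z$.

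Take any $\rho$ of these $\rho+1$ families whose classes are independent, in any order, and let $W'$ be the remaining one. The set $G$ of lemma \ref{sweep} meets $\loc(W'_z)$ in dimension at least $r-1-\delta>0$. So the first coordinate of $[W']$ is nonnegative. As the order was arbitrary, all its coordinates are nonnegative.

In particular $[W]=\sum a_i[V_i]$ with $a_i\ge0$. Choose $j$ with $a_j>0$, and apply the same conclusion to
$$[V_j]=\frac1{a_j}\Big([W]-\sum_{i\ne j}a_i[V_i]\Big).$$
We get $a_i=0$ for $i\ne j$, and then $[W]=[V_j]$ by comparing degrees.

By corollary \ref{lines} (1), every rational curve is therefore a nonnegative integral combination of the $[V_j]$. These classes span $\cone(X)$ by the Cone Theorem. By theorem \ref{hw} they are a basis of $H_2(X,\Z)$ modulo torsion, whose dual is $\pic(X)$.\qed

\medskip
Let $\pi_j:X\to Y_j$ be the contraction of the face spanned by $[V_{j+1}],\dots,[V_\rho]$. We get a tower
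$$X=Y_\rho\to Y_{\rho-1}\to\dots\to Y_0=\{pt\}.$$
Put $f_j=\dim Y_j-\dim Y_{j-1}$.

\begin{lemma}\label{tower}
We have $d_j-1\le f_j\le d_j-1+\delta$ and $H_1^{f_1}\cdots H_\rho^{f_\rho}>0$. The variety $Y_j$ is locally factorial, $\pic(Y_j)$ has basis $H_1,\dots,H_j$, and $-K_{Y_j}-\sum_{i\le j}d_iH_i$ is pseudoeffective.
\end{lemma}

{\bf Proof.}\quad By corollary \ref{lines} (3), a general fiber of $\pi_{j-1}$ contains a line of $V_j$, hence a set $\loc((V_j)_z)$. The map $\pi_j$ is finite on this set, so $f_j\ge d_j-1$. The upper bound follows from $\sum f_j=n$. The intersection number is positive because $H_j$ is ample on the fibers of $Y_j\to Y_{j-1}$.

A prime divisor of $X$ which does not dominate $Y_j$ misses a general fiber of $\pi_j$, so it is trivial on $V_{j+1},\dots,V_\rho$. It is therefore the pullback of an effective Cartier divisor. This gives the assertions on factoriality and on $\pic(Y_j)$, and it shows that no divisor is mapped to codimension two.

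For the foliation $\F$ defined by $\pi_j$ we then have $K_\F=K_X-\pi_j^*K_{Y_j}-E$ with $E$ effective. The divisor $K_X+\sum_{i>j}d_iH_i$ is trivial on the fibers, so $K_\F+\sum_{i>j}d_iH_i$ is pseudoeffective by (e). The last assertion follows.\qed

\section{Bounding the Hilbert series}\label{shilb}

We prove theorem \ref{main} by induction on $\rho$. From now on we assume it for Picard number $\rho-1$, if $\rho>1$, and we take $r$ large. The letter $C$ denotes a positive integer which depends only on $\rho$ and $\delta$ and may change from line to line. {\sf Bounded} means bounded by such a constant.

\begin{lemma}\label{alpha}
There is $\alpha\in\Z^\rho$, with $1\le\alpha_i\le C$, such that $\alpha\cdot a\ge|a|$ for every pseudoeffective class $a$.
\end{lemma}

{\bf Proof.}\quad For $\rho=1$ take $\alpha=1$. For $\rho>1$, let $F$ be a general fiber of $\pi_1$. It has dimension at most $(\rho-1)(r-1)+\delta$, and it contains lines of $V_2,\dots,V_\rho$. By proposition \ref{chain}, applied to a point of $F$, its Picard number is $\rho-1$. Hence $F$ satisfies $(*)$, with nef basis $H_2,\dots,H_\rho$. Let $\alpha'$ be the vector given by induction.

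Every generator of the Cox ring of $F$ has $\alpha'$-degree at least one. By the induction hypothesis, the spectrum of this ring is then an affine variety of bounded degree, and a section of degree $a'$ is given by a polynomial of degree at most $\alpha'\cdot a'$. By B\'ezout's theorem there is a bounded integer $C_1\geq 1$ such that every effective divisor of class $a'$ on $F$ has multiplicity at most $C_1|a'|$ at every point.

Let $D$ be an effective divisor on $X$ of class $(a_1,a')$, with $a_1<0$. Then $a'\ne0$. Put $\varepsilon=1/(2C_1|a'|)$ and $\tau=d_1-\varepsilon a_1$. The multiplier ideal $\mathcal J$ of $\varepsilon D$ is trivial along a general fiber of $\pi_1$. For $k>-\tau$ the divisor $kH_1-K_X-\varepsilon D$ is ample, so Nadel vanishing gives
$$\chi(\mathcal J\otimes kH_1)=h^0(\mathcal J\otimes kH_1).$$
The left hand side is thus a nonzero polynomial in $k$, of degree at most $f_1$, which vanishes at the integers in $(-\tau,0)$. Hence $\tau\le f_1+1\le d_1+\delta$, that is, $-a_1\le2C_1\delta|a'|$. We can take $\alpha=(1,(4C_1\delta+1)\alpha')$.\qed

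\begin{proposition}\label{hilb}
For $1\le j\le\rho$ and $\theta>0$ we have
$$\sum_{a\in\Z^j}h^0\Big(X,\sum_{i\le j}a_iH_i\Big)e^{-\theta\,\alpha\cdot a}\ \le\ (1-e^{-\theta/C})^{-C}\prod_{i\le j}(1-e^{-\theta\alpha_i})^{-f_i}.$$
\end{proposition}

{\bf Proof.}\quad The sections in question are pulled back from $Y=Y_j$. We compute degrees and slopes on $Y$ with respect to the curve class $(\alpha_1,\dots,\alpha_j)$. Since $Y$ is locally factorial, all degrees are integers. Let $\lambda_1\le\dots\le\lambda_{\dim Y}$ be the list in which each $\alpha_i$, $i\le j$, is taken $f_i$ times.

We will twice use Karamata's inequality in the following form. If two nondecreasing finite sequences satisfy $\sum_{k\le q}u_k\ge\sum_{k\le q}v_k$ for all $q$, then $\sum\phi(u_k)\le\sum\phi(v_k)$ for every convex decreasing function $\phi$.

\medskip
{\bf Step 1.}\quad {\it A torsion free quotient of $T_Y$ of rank $q>0$ has degree at least $\max\{1,\ \lambda_1+\dots+\lambda_q-C\}$.}

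\smallskip
The sheaf $T_X$ maps generically onto the pullback of such a quotient. So the degree is at least one, by (f) and lemma \ref{alpha}. By (d), every step $\F$ of the Harder--Narasimhan filtration of $T_Y$ is then a foliation with algebraic leaves.

Let $\widetilde Z$ be a resolution of the closure of a general leaf. Let $Z_i$ be its image in $Y_i$, and put $b_i=\dim Z_i-\dim Z_{i-1}$. Then $\sum b_i=\rk\F$, and $b_i\le f_i$ because the leaf passes through a general point. The polynomial
$$\chi\Big(\widetilde Z,K_{\widetilde Z}+\sum t_iH_i\Big)$$
has total degree $\rk\F$, and its coefficient of $\prod t_i^{b_i}$ is positive. Taking finite differences, we see that it does not vanish at some integral point with $1\le t_i\le b_i+1$. At such a point it equals $h^0$, by Kawamata--Viehweg vanishing. By (e), $K_\F+\sum(b_i+1)H_i$ is pseudoeffective, so
$$\deg\F\le\sum b_i\alpha_i+C.$$

Thus $\deg\F-C$ is at most the sum of the $\rk\F$ largest $\lambda_k$. This sum is a concave function of the rank, so the same bound holds for every subsheaf of $T_Y$. On the other hand, $\deg T_Y\ge\sum\lambda_k-C$ by lemma \ref{tower}. Subtracting gives the claim.

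\medskip
Let $Y^\circ$ be the smooth locus of $Y$, and let $\widehat Y\to Y^\circ$ be the $(\C^*)^j$-torsor defined by $H_1,\dots,H_j$. Its tangent bundle descends to the Atiyah extension
$$0\to\Ol^{\oplus j}\to\A\to T_{Y^\circ}\to0.$$
We extend sheaves on $Y^\circ$ reflexively to $Y$, and we ignore subsets of codimension two. Let $\mu_1\le\dots\le\mu_N$ be the slopes of $\A$.

\medskip
{\bf Step 2.}\quad {\it We have $\mu_1>0$, and $\prod_k(1-e^{-\theta\mu_k})^{-1}$ is at most the right hand side of the statement.}

\smallskip
Let $Q$ be a torsion free quotient of $\A$ of rank $q>0$. It is an extension of a quotient of $T_Y$, of rank at least $q-j$, by a quotient of $\Ol^{\oplus j}$. By Step 1,
$$\deg Q\ge\max\{0,\ \lambda_1+\dots+\lambda_{q-j}-C\}.$$
If $\deg Q=0$, then $Q$ is trivial and $\Ol^{\oplus j}$ surjects onto it. In that case a nonzero complex combination of $H_1,\dots,H_j$ has zero Atiyah class on $Y^\circ$. It then has degree zero on all general complete intersection curves, which is impossible by the Hodge index theorem. So $\deg Q\ge1$.

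It follows that $\mu_1\ge\eta$, where $\eta=1/(C+j+1)$. Put $K=2(C+j)$, and consider the sequence formed by $K$ copies of $\eta$ followed by $\lambda_1,\lambda_2,\dots$. Since $\lambda_k\ge1$, the first $N$ partial sums of this sequence do not exceed those of the $\mu_k$. Now apply Karamata's inequality with $\phi(u)=-\log(1-e^{-\theta u})$.

\medskip
{\bf Step 3.}\quad {\it The left hand side of the statement is at most $\prod_k(1-e^{-\theta\mu_k})^{-1}$.}

\smallskip
Choose a homogeneous basis $\sigma_1,\sigma_2,\dots$ of the Cox ring of $Y$, with degrees $a^{(1)},a^{(2)},\dots$, ordered so that the numbers $u_k=\alpha\cdot a^{(k)}$ are nondecreasing. Let $v_1\le v_2\le\dots$ be the list of the numbers $\sum l_k\mu_k$, for $l\in\mathbb N^N$.

The bundle of $m$-jets of functions on $\widehat Y$ descends to a bundle $\mathcal P^m$ on $Y^\circ$. It has a filtration with graded pieces $S^l\A^*$, $0\le l\le m$. Hence a subsheaf of $\mathcal P^m$ of rank $q$ has degree at most $-(v_1+\dots+v_q)$.

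The sections $\sigma_1,\dots,\sigma_q$ are linearly independent functions on $\widehat Y$. For large $m$ their jets give an injection
$$\bigoplus_{k\le q}\Ol(-a^{(k)})\to\mathcal P^m.$$
Therefore $u_1+\dots+u_q\ge v_1+\dots+v_q$ for every $q$. We conclude by Karamata's inequality with $\phi(u)=e^{-\theta u}$.\qed

\section{Proof of theorem \ref{main}: the ladder}\label{sladder}

We call {\sf rung} a normal irreducible Gorenstein subvariety $Z\subset X$, with canonical singularities, such that $-K_Z=\sum c_iH_{i|Z}$ with integers $c_i\ge2$.

\begin{lemma}\label{rung}
Let $Z$ be a rung, and suppose that $H=H_{j|Z}$ is numerically nontrivial and has a nonzero section. Suppose also that the image of $\bs|H|$ under the morphism defined by a large multiple of $H$ has dimension at most $b$, where $b\ge0$ and $c_j\ge b+3$. Then, for general $D\in|H|$, the pair $(Z,D)$ is plt and $D$ is a rung.
\end{lemma}

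{\bf Proof.}\quad By Bertini's theorem the pair is plt outside $\bs|H|$. Suppose that it is not plt, and let $t\le1$ be the log canonical threshold of $D$. Then $(Z,tD)$ has a minimal log canonical center $W\subset\bs|H|$.

By subadjunction \cite{Ka} there is a klt pair $(W,\Delta)$ such that $-(K_W+\Delta)-(c_j-2)H$ is ample. So $\chi(W,kH)=h^0(W,kH)$ for $k\ge2-c_j$. This polynomial has degree at most $b$, and its value at $0$ is $1$. If $H_{|W}$ were numerically nontrivial, the polynomial would have $c_j-2>b$ roots. Hence $H_{|W}\equiv0$ and $h^0(W,H)=1$.

As $H-K_Z-tD$ is ample, $H^1(Z,\mathcal I_W\otimes H)=0$ by the vanishing theorem for log canonical centers \cite{Fj}. So the section on $W$ extends to $Z$, which contradicts $W\subset\bs|H|$.

The divisor $D$ is connected, because $H^1(Z,-H)=0$. By adjunction it is normal, Gorenstein and klt, hence canonical.\qed

\begin{proposition}\label{ladder}
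There are bounded integers $e_1,\dots,e_\rho\ge3$ with the following property. Put $s_j=d_j-e_j$. Cut $X$ successively by $s_1$ general members of $|H_1|$, then by $s_2$ general members of $|H_2|$, and so on. Then every step is as in lemma \ref{rung}. The last rung $X'$ has bounded dimension, and the intersection numbers of the $H_i$ on $X'$ are bounded.
\end{proposition}

{\bf Proof.}\quad Fix $j$, take $\theta\in[1,2]$, and put $t_i=e^{-\theta\alpha_i}$. For a rung $Z$ set
$$\Phi_Z=\sum_{a\in\mathbb N^j}h^0\Big(Z,\sum a_iH_i\Big)t^a.$$
Let $D\in|H_{i|Z}|$ be the next rung, with $i\le j$. For every nef class $a$ we have $H^1(Z,a-H_i)=0$. So the sections of $a$ lift from $D$ to $Z$, and
\begin{equation}\label{cut}
\Phi_D\le(1-t_i)\,\Phi_Z.
\end{equation}

Suppose that $e_1,\dots,e_{j-1}$ have been chosen, and let $Z$ be the rung obtained after the cuts by $H_1,\dots,H_{j-1}$. Let $\nu$ be the numerical dimension of $H=H_{j|Z}$. By lemma \ref{tower}, the numbers $f_i-s_i$, $i<j$, are nonnegative and bounded, and
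$$f_j\le\nu\le\dim Y_j-\sum_{i<j}s_i\le f_j+C.$$
By Kawamata--Viehweg vanishing, $\chi(Z,kH)=h^0(Z,kH)$ for $k>-d_j$, and this is zero for $-d_j<k<0$. Therefore
$$\sum_{k\ge0}h^0(Z,kH)\,t^k=\frac{h(t)}{(1-t)^{\nu+1}},$$
where $h$ is a polynomial of degree at most $\nu+1-d_j\le C$.

By proposition \ref{hilb} and \eqref{cut}, the value of this series at $t=t_j$ is at most $C(1-t_j)^{-f_j}$. So $0\le h\le C$ on the interval $[e^{-2\alpha_j},e^{-\alpha_j}]$. Since $\deg h$ and $\alpha_j$ are bounded, the coefficients of $h$ are bounded.

By the Base Point Free Theorem, $H$ is the pullback of an ample line bundle $\overline H$ under a contraction $Z\to\overline Z$, with $\dim\overline Z=\nu$. We have
$$\overline H^{\,\nu}=h(1)\le C,\qquad h^0(\overline H)=\nu+1+h'(0)\ge d_j-C.$$
Fujita's inequality \cite[Theorem I.4.2]{FuT} now gives
$$\dim\bs|\overline H|<\nu+\overline H^{\,\nu}-h^0(\overline H)\le C.$$

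Take $e_j=C+3$, where $C$ is the largest of these constants. Each cut by $H$ lowers both $h^0(H)$ and $c_j$ by one, and does not enlarge the base locus. Moreover $H$ stays numerically nontrivial, since $s_j<\nu$. So lemma \ref{rung} can be applied $s_j$ times.

At the end, $\dim X'=\sum(f_j-s_j)$ is bounded. For $j=\rho$ and $\theta=1$, proposition \ref{hilb} and \eqref{cut} give $\Phi_{X'}\le C$. Hence
$$0\le\chi(X',a)=h^0(X',a)\le Ce^{\alpha\cdot a}\qquad\text{for all }a\in\mathbb N^\rho.$$
This bounds the coefficients of the polynomial $\chi(X',a)$, and so the intersection numbers.\qed

\section{Proof of theorem \ref{main}: the equations}

The equations of the cuts lift to sections $x_{j,i}\in H^0(X,H_j)$, $1\le i\le s_j$. For a rung $Z$ of the ladder put
$$R_Z=\bigoplus_{a\in\Z^\rho}H^0\Big(Z,\sum a_iH_i\Big),$$
and let $\widehat Z\to Z$ be the torsor under $T=(\C^*)^\rho$ defined by the $H_i$.

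\begin{lemma}\label{regular}
The $x_{j,i}$ form a regular sequence in $R$, and $R/(x_{j,i})=R_{X'}$.
\end{lemma}

{\bf Proof.}\quad We prove the following by descending the ladder. The quotient of $R$ by the equations of $Z$ is a normal Gorenstein domain, and the complement of $\widehat Z$ in its spectrum $A$ has codimension at least two. This implies that the quotient is $R_Z$. The statement holds for $Z=X$ by \cite{BCHM,GOST}.

Assume it for $Z$. The canonical module of $A$ is generated by a form which, locally on $\widehat Z$, is the product of a generator of $\omega_Z$, the invariant volume form of $T$, and the character $-K_Z$.

Let $v$ be a $T$-invariant divisorial valuation with center on $A$, and let $w$ be its restriction to $\C(Z)$. On a section $\sigma$ of degree $a$ we have $v(\sigma)=w(\sigma)+\lambda\cdot a$, for some $\lambda\in\Z^\rho$. Since multiples of the $H_i$ are spanned, $\lambda_i\ge0$ for all $i$. Also $\lambda=0$ exactly when the center of $v$ meets $\widehat Z$. From the local form of the generator, the log discrepancies satisfy
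\begin{equation}\label{discr}
a_A(v)=a_Z(w)+\lambda\cdot(-K_Z),
\end{equation}
where $a_Z(w)=0$ if $w$ is trivial.

Let $D$ be the next rung, with equation $x$, and put $A'=\{x=0\}\subset A$. Subtracting $v(x)$ from \eqref{discr} gives
$$a_{A,A'}(v)=a_{Z,D}(w)+\lambda\cdot(-K_Z-D).$$
This is positive if $\lambda\ne0$. Since $(Z,D)$ is plt, an equivariant log resolution shows that $A'$ is a prime divisor and that $(A,A')$ is plt. So $A'$ is normal and Gorenstein.

Taking residues, we see that \eqref{discr} holds for $A'$ and $D$ as well. A prime divisor of $A'$ outside $\widehat D$ would have log discrepancy $1$ and $\lambda\ne0$. But then $\lambda\cdot(-K_D)\ge2$, a contradiction.\qed

\begin{lemma}\label{bounded}
The ring $R_{X'}$ has a minimal homogeneous presentation
$$R_{X'}=\C[y_1,\dots,y_p]/(G_1,\dots,G_q)$$
in which $p$, $q$ and all the degrees are bounded.
\end{lemma}

{\bf Proof.}\quad Since $\dim X'$ is bounded, a bounded multiple $M$ of $L$ is very ample on $X'$ \cite{Ko2}. By Castelnuovo--Mumford regularity, so is $H_i+(\dim X'+1)M$. These bundles embed $X'$ with bounded degree in a product of projective spaces of bounded dimension. Hence the varieties $X'$, together with the line bundles $H_i$, belong to finitely many algebraic families.

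By Noetherian induction it is enough to treat a dense open subset of an irreducible base $S$ in which our varieties are dense. After shrinking, $S$ is smooth and affine, and the family is a flat family of Gorenstein canonical Fano varieties. The multisection ring $\mathcal R$ of the $H_i$ on the total space is finitely generated over $\Ol(S)$ by \cite{BCHM}.

Shrinking again, $\spec\mathcal R\to S$ is flat with normal integral fibers, and in each fiber the complement of the torsor has codimension at least two. Then the fibers of $\mathcal R$ are the multisection rings of the fibers. One presentation of $\mathcal R$ therefore bounds all of them.\qed

\medskip
We can now conclude. Write $x$ for the set of the $s=\sum s_j$ variables $x_{j,i}$. The vector $\alpha$ gives a positive grading of $R$, so $R$ is flat over $\C[x]$ by lemma \ref{regular}. The presentation of lemma \ref{bounded} therefore lifts to
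$$R=\C[x,y]/(F_1,\dots,F_q),\qquad F_l=G_l(y)+\sum_m g_{l,m}(x)\,y^m,$$
with $F_l$ homogeneous and $g_{l,m}(0)=0$. Since $p$, $q$ and the degrees are bounded, the number of the coefficients $g_{l,m}$ is bounded. Consider
$$\Sigma=\{\,y=0,\ g_{l,m}(x)=0\text{ for all }l,m\,\}\subset\spec R.$$
This set contains the origin, so it has dimension at least $s-C$. As $\dim R=s+\dim R_{X'}$, it has bounded codimension in $\spec R$.

On the other hand, $\spec R$ is smooth along $\widehat X$. If at a point there is, for every $j$, a nonzero coordinate $x_{j,i}$, then a section of $L$ is nonzero there, and the point lies in $\widehat X$. So the singular locus is contained in
$$\bigcup_j\{x_{j,1}=\dots=x_{j,s_j}=0\}.$$
By lemma \ref{regular} this set has codimension $\min s_j\ge r-C$. Thus, for large $r$, $\Sigma$ contains a smooth point $z$ of $\spec R$.

By the definition of $\Sigma$, the fiber through $z$ of the flat morphism $\spec R\to\mathbb A^s$ is $\spec R_{X'}$, and $z$ is its vertex. The local ring of $R_{X'}$ at the vertex is then the quotient of a regular local ring by a regular sequence. So the minimal relations $G_1,\dots,G_q$ form a regular sequence, and hence so do $F_1,\dots,F_q$. Assertions (1) and (2) of theorem \ref{main} follow from proposition \ref{ladder} and lemma \ref{bounded}.\qed

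\end{document}
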